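\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\lra{\longrightarrow}
\def\Hom{\mathrm{Hom}}
\def\End{\mathrm{End}}
\def\BN{\mathit{BN}}
\newcommand{\mc}{\mathcal}
\newcommand\s{\mathfrak s}
\newcommand\Bx{\mathsf B}
\newcommand\wt{\widetilde}
\newcommand\tr{\operatorname{tr}}
\newcommand\wri{\operatorname{wr}}
\newcommand\tb{\operatorname{tb}}
\newcommand\rot{\operatorname{rot}}
\newcommand\slk{\operatorname{sl}}

\makeatletter \@addtoreset{equation}{section} \makeatother
\renewcommand\theequation{\thesection.\arabic{equation}}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newenvironment{proof}{\noindent\emph{Proof}.}{\hfill $\square$\medskip}
\newenvironment{rmk}{\noindent\emph{Remark}:}{\medskip}

\title{\vspace{-1cm} Positive braids, Khovanov homology, and curves on irregular surfaces}
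\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Khovanov homology gives sharp genus bounds in closed algebraic
surfaces which are minimal and of maximal Albanese dimension. This proves the
Thom conjecture for these surfaces without gauge theory. It also shows that a
connected sum of complex curves minimises genus in a connected sum of any
number of such surfaces.
\end{abstract}

\renewcommand\contentsname{\vspace{-1cm}}
\tableofcontents

\section{Introduction}

Khovanov homology is known to bound the genus of surfaces in several
four-manifolds:
\begin{itemize}
\item The four-ball, where the bound is sharp for pieces of algebraic curves
\cite{Ra, Pl}.
\item Boundary sums of copies of $S^1\times B^3$ or of $S^2\times B^2$
\cite{MMSW}.
\item Connected sums of copies of $\overline{\mathbb{CP}}{}^2$ \cite{MMSW, Re}.
\item Two-handlebodies with sufficiently negative framings \cite{RW}.
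\end{itemize}
These bounds are sensitive to orientation. Khovanov and Thomas met the same
asymmetry for braid cobordisms: the positive ones are pieces of algebraic
curves and have nonzero invariants, while the invariants of negative ones tend
to vanish. They suggested \cite[Section 3.4]{KT} that this is of the same
nature as the nonvanishing of Donaldson's invariants on algebraic surfaces. We
prove a form of this statement for a large class of closed algebraic surfaces,
including many of general type.

\medskip

For a link $L\subset S^3$ let $\BN(L)$ be Bar-Natan's filtered deformation of
Khovanov homology over $\F_2$. It has a basis of canonical generators $\s_o$,
one for each orientation $o$ of $L$. We write $q$ for the filtration degree
and $s$ for the resulting Rasmussen invariant of knots.

Let $X$ be a connected oriented smooth four-manifold and $B$ a ball in its
interior. Let $\Sigma\subset\mathrm{int}\,X\setminus\mathrm{int}\,B$ be a
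compact orientable surface, not necessarily connected, whose boundary is a
link $L$ in $\partial B=S^3$. We always orient this sphere as the boundary of
$B$. Each orientation $o$ of $\Sigma$ gives a class $[\Sigma,o]$ in
$H_2(X,B)=H_2(X)$. Unless we say otherwise, \emph{$H_2$ has coefficients in
$\Z[\frac12]$}. For $\beta\in H_2(X)$ set
\begin{equation} \label{zdef}
z_\beta(\Sigma)\ =\sum_{[\Sigma,o]=\beta}\s_{\partial o}\ \in\ \BN(L).
\end{equation}
When $X=S^4$ this is the value of the cobordism map of $\Sigma$, and
Rasmussen's bound comes from the inequality $q(z_0(\Sigma))\ge\chi(\Sigma)$.

A compact K\"ahler surface has \emph{maximal Albanese dimension} if the image
of its Albanese map is a surface. Abelian surfaces, products of curves of
positive genus, and all smooth surfaces finite over a surface in an abelian
variety are minimal examples.

\begin{theorem} \label{main}
Let $X$ be a minimal compact K\"ahler surface of maximal Albanese dimension,
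and $C\subset X$ a smooth complex curve, possibly empty or disconnected. Then
for every $\Sigma$ as above,
$$
q\big(z_{[C]}(\Sigma)\big)\ \ge\ \chi(\Sigma)-\chi(C).
$$
\end{theorem}

Equality holds when $C$ is connected and $\Sigma$ is $C$ minus a disc. In
contrast with the Donaldson and Seiberg-Witten invariants, the classes
(\ref{zdef}) survive connected sums. Put $g(C)=1-\chi(C)/2$ for
$C\ne\emptyset$, and $g(\emptyset)=0$.

\begin{theorem} \label{sums}
Let $(X_i,C_i)$, $1\le i\le k$, be as in Theorem~\ref{main}. Let $\Sigma$ be a
connected oriented surface in $(X_1\#\cdots\#X_k)\setminus\mathrm{int}\,B$ of
class $\sum[C_i]$, bounded by a knot $K\subset\partial B$. Then
$$
2g(\Sigma)+s(K)\ \ge\ 2\sum_{i=1}^kg(C_i).
$$
In particular, if the $C_i$ are connected then $C_1\#\cdots\#C_k$ has the
least genus of any connected smoothly embedded surface in its homology class
in $X_1\#\cdots\#X_k$.
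\end{theorem}

For $k=1$ the last sentence is the Thom conjecture for $X_1$. This is known
from Seiberg-Witten theory \cite{KM, MST, OS}, and only the proof is new. For
$k\ge2$ the Seiberg-Witten invariants vanish. Their stable cohomotopy
refinement can survive for up to four summands \cite{Ba}, but an adjunction
inequality for the sum of the canonical classes reads
$2g-2\ge\sum(2g(C_i)-2)$, which falls short by $k-1$ in the genus. To our
knowledge the additivity is new for every $k\ge2$.

\medskip

The proof has a local and a global part. The local part concerns Stein
domains.

\begin{theorem} \label{stein}
If $W$ is a Stein domain of complex dimension two, then
$q(z_\beta(\Sigma))\ge\chi(\Sigma)+\beta^2+|c_1(W)\cdot\beta|$ for all
$\Sigma$ and all $\beta\in H_2(W)$.
\end{theorem}

The genus bound that this implies is due to Lisca and Mati\'c \cite{LM}. To
prove it we deform the complexes of tangles in Section~\ref{sec-def}, with one
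variable for each strand. In Section~\ref{sec-nat} we study natural
transformations from the identity to the positive full twist. We show that the
sum of their traces over all permutation braids is divisible by the
Vandermonde determinant. In Section~\ref{sec-stein} the quotient yields the
cycle needed for a Stein handle.

The global part is Section~\ref{sec-closed}. The surface $X$ has an abelian
cover exhausted by pseudoconvex domains. A counterexample to
Theorem~\ref{main} can be repeated over a large cube in this cover and joined
to the preimage of $C$ near the faces. A count of fixed points modulo 2 shows
that the terms of (\ref{zdef}) do not cancel. The gain is proportional to the
volume of the cube and the loss only to the area of its boundary, which
contradicts Theorem~\ref{stein}. The method does not reach simply connected
surfaces; see Section~\ref{sec-fails}.

\medskip

Several of the ideas are borrowed. The classes (\ref{zdef}) are a mod 2, dual
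form of the canonical generators in the Lee deformation \cite{RW, MWW2} of the
skein lasagna modules of \cite{MWW}. Theorems~\ref{main} and \ref{stein} play
the role of lower bounds for the lasagna $s$-invariants of Ren and Willis, who
also formulate a conjecture about Stein two-handlebodies \cite{RW}. We do not
use that theory, but the reduction to cables and the treatment of connected
sums follow \cite{MN, MMSW, RW}. The deformation is due to Batson and Seed
\cite{BS}. Its form with polynomial variables, and the splitting map of the
full twist, are from Gorsky and Hogancamp \cite{GH}; see also \cite{Sa}. Our
degree estimate is a version of Ng's \cite{Ng}. Hochschild complexes of arc
rings were used for related purposes in \cite{Ro, MMSW}, and the congruences
in Lemma~\ref{gkm} are those of \cite{GKM} for the flag variety. Large cyclic
covers were used for genus bounds by Kronheimer \cite{Kr}.

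%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Complexes of labelled tangles} \label{sec-def}

\subsection{Notation}

Let $\Bbbk=\F_2[H]$ and $V=\Bbbk[t]/(t^2+Ht)$, with counit $1\mapsto0$,
$t\mapsto1$. We use the corresponding category of crossingless tangles and
dotted cobordisms \cite{BN}. Its grading is denoted $\delta$. Thus
$\delta(H)=-2$, the elements $1,t\in V$ have degrees $1,-1$, and
$\langle j\rangle$ raises degrees by $j$. If $a,b$ have $2n$ ends and glue to
form $c$ circles, then
$$
\Hom(a,b)=V^{\otimes c}\langle-n\rangle.
$$
A saddle has degree $-1$ and a dot has degree $-2$. A circle is isomorphic to
$\emptyset\langle1\rangle\oplus\emptyset\langle-1\rangle$, so every object is
a sum of shifted \emph{matchings}, i.e.\ crossingless tangles without circles.
The counit gives a trace $\tr\colon\End(a)\to\Bbbk$ of degree $2n$. It
satisfies $\tr(fg)=\tr(gf)$, and this pairing of $\Hom(a,b)$ with $\Hom(b,a)$
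is perfect. The substitution $t\mapsto t+H$ defines an involution $\iota$ of
the category which fixes undotted cobordisms.

The complex of a link diagram is graded by homological degree $h$ and by
$\delta$. We do not shift the $\delta$-degrees of the resolutions, so the
differential has bidegree $(h,\delta)=(1,-1)$ and $\delta$ is independent of
orientation. The usual quantum degree is $\delta+h+\wri$, where $\wri$ is the
writhe. Setting $H=1$ gives a filtered complex with homology $\BN(L)$. Here
$q(z)$ is the largest $j$ such that $z$ has a representative in quantum
degrees $\ge j$, and $q(0)=\infty$. We use the following standard facts
\cite{Ra, Tu}.
\begin{itemize}
\item[(a)] If $L$ is oriented by $o$, then $\s_{o'}$ has $h=0$ exactly when
$o'$ and $o$ have equal writhe. In that case they define the same grading and
filtration. For a knot $K$, $q(\s_o+\s_{\bar o})=s(K)+1$.
\item[(b)] An oriented cobordism $S$ from $L_0$ to $L_1$ gives a map
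$\BN(L_0)\to\BN(L_1)$ of filtered degree $\chi(S)$. It sends $\s_o$ to
$\sum\s_{O|L_1}$, summed over the orientations $O$ of $S$ which extend $o$.
\item[(c)] $\BN$ takes split unions to filtered tensor products.
\item[(d)] $\iota$ preserves $q$ and exchanges $\s_o$ with $\s_{\bar o}$.
Since $\iota\equiv1$ modulo $H$, we have $q(z+\iota z)\ge q(z)+2$.
\end{itemize}

Several balls in $X$ can be joined into one along arcs which miss $\Sigma$.
So by (c) we may allow several balls in (\ref{zdef}) and in
Theorems~\ref{main} and \ref{stein}. If $e$ is the normal Euler number of
$\Sigma$ relative to the blackboard framing of $L$, then
\begin{equation} \label{square}
[\Sigma,o]^2=e+\wri(L,\partial o),
\end{equation}
and $e$ does not depend on $o$. By (a), $q(z_\beta(\Sigma))$ is therefore
unambiguous.

\subsection{The deformation}

Let $R$ be a bigraded commutative $\Bbbk$-algebra. A \emph{curved complex} is
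a finite sum of shifted crossingless tangles together with an endomorphism $d$
of bidegree $(1,-1)$, with coefficients in $R$, whose square is a given linear
combination $\omega$ of the identity and of dots at the boundary points. Such
an $\omega$ commutes with all morphisms. So the morphisms between two curved
complexes of the same curvature form an ordinary complex.

Let $D$ be an oriented tangle diagram with a chessboard shading. Label each
strand by an element of $R$ of bidegree $(2,0)$. For an edge $e$ let $t_e$ be
the dot on $e$. Put $x_e=t_e$ if the region to the left of $e$ is shaded, and
$x_e=t_e+H$ otherwise.

At a crossing let $I$ be the oriented resolution, $U$ the other one, and $S$
the saddle in either direction. If $e,e'$ are opposite edges at the crossing,
neck cutting gives
\begin{equation} \label{S2}
S^2=t_e+t_{e'}+H=x_e+x_{e'}.
\end{equation}
Let $\zeta$ be the sum of the two labels at the crossing. Place $I$ in degree
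$h=0$, and assign to the crossing the sum $I\oplus U$ with differential
$$
\begin{array}{llll}
\text{positive crossing:} & S\colon I\to U, & \zeta S\colon U\to I, & h(U)=1,\\
\text{negative crossing:} & S\colon U\to I, & \zeta S\colon I\to U, & h(U)=-1.
\end{array}
$$
Let $[D]$ be the planar tensor product of these. By (\ref{S2}) the interior
edges cancel from $d^2$. So $[D]$ is a curved complex whose curvature is the
sum of $(\text{label})\cdot x_e$ over the ends $e$ of $D$. When the labels
vanish it is the usual complex, and (\ref{S2}) shows that $x_e$ and $x_{e'}$
are then homotopic.

The map which is $1$ on $I$ and $\zeta$ on $U$ is a chain map of bidegree
$(0,0)$ from the positive crossing to the negative one. We call it a
\emph{crossing change}. It is an isomorphism if $\zeta$ is invertible.

\begin{lemma} \label{reid}
Each Reidemeister move induces a homotopy equivalence of curved complexes,
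supported in the disc of the move and preserving $h$ and $\delta+\wri$.
\end{lemma}

\begin{proof}
We may take the labels to be independent variables. At labels zero we have the
usual equivalence. Each side of the move is then equivalent to a matching with
some of its ends braided, and braiding is invertible. So the Hom complex
between the two sides has cohomology only in degree $h=0$. The obstruction to
extending the equivalence to order $j\ge1$ in the labels lies in degree
$1-2j$, and vanishes. The process ends because the complexes are bounded.

The cone of the extension is contractible at labels zero, by a homotopy
$\kappa$ say. Then $d\kappa+\kappa d$ is the identity plus a nilpotent map. It
is therefore invertible, and the cone is contractible.
\end{proof}

A \emph{colouring} of $D$ assigns $0$ or $H$ to each strand. We identify it
with the orientation obtained by reversing the strands of colour $0$.

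\begin{lemma} \label{colour}
After inverting $H$ and splitting idempotents, $[D]$ is the direct sum of a
contractible curved complex and of one object $D_o$ with zero differential for
each colouring $o$. The object $D_o$ is the summand of the $o$-oriented
resolution on which every $x_e$ acts by the colour of $e$.
\end{lemma}

\begin{proof}
The $x_e/H$ are commuting idempotents which commute with $d$, so we decompose
$[D]$ by their eigenvalues. Suppose $x_e\ne x_{e'}$ for opposite edges at some
crossing. By (\ref{S2}), $H^{-1}S$, taken in the direction of $\zeta S$,
contracts that summand. Otherwise the eigenvalues form a colouring. Then at
each crossing only $I$ contributes if the two colours agree, and only $U$ if
they differ.
\end{proof}

For a link diagram, $D_o$ is spanned by the tensor product of one factor $t$
or $t+H$ for each Seifert circle of $o$. This element is therefore a cycle for
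all values of the labels, and it represents $\s_o$.

We will use two further consequences. First, $V[H^{-1}]$ is a product of two
Frobenius algebras of rank one. So two objects of the form $D_o$ have no maps
between them if their boundary colours differ. If the colours agree, the maps
form a free module of rank one generated by an isomorphism. The trace of the
identity of $D_o$ is a power of $H$. Second, a crossing change acts on $D_o$
by $1$ if the two colours at the crossing agree and by $\zeta$ if they differ.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Natural transformations} \label{sec-nat}

\subsection{Diagrams with a box}

Braids and string links are oriented upwards, and in a product the left factor
is on top. A \emph{box} is a hole in a diagram with $n$ incoming legs at the
bottom, labelled $y_1',\dots,y_n'$, and $n$ outgoing legs at the top, labelled
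$y_1,\dots,y_n$. We work over $R=\Bbbk[y,y']$, adjoining further labels when
needed. Fix a shading around the box, and let $\omega$ be the curvature
determined by its legs.

A diagram $G$ with a box gives a functor $a\mapsto G(a)$ on matchings, by
filling in the box. If the shading of $G$ at the box is opposite to the fixed
one, we let morphisms act through $\iota$. Then the differential $d_G$ coming
from the crossings of $G$ satisfies $d_G^2=\omega_G+G(\omega)$, where
$\omega_G$ is the curvature determined by the outer boundary.

We need natural transformations with all their higher homotopies. Choose
homogeneous $\Bbbk$-bases of the spaces $\Hom(a,b)$ between matchings,
containing the identity maps. All other basis elements have $\delta\le-1$.
Let $\Omega$ be the path algebra over $R$ of the following quiver. The
vertices are the matchings, and each basis element $\alpha\colon a\to b$ gives
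an arrow $\xi_\alpha\colon a\to b$ of bidegree $(1,-1-\delta(\alpha))$. Put
$\xi=\sum\xi_\alpha\otimes\alpha$, and define a derivation $\partial$ of
$\Omega$ by
$$
\partial\xi=\omega+\xi^2.
$$
Since $\omega$ is central, $\partial^2=0$. For diagrams $G,G'$ with the same
outer boundary, set
\begin{eqnarray*}
\mc N(G,G') &=& \bigoplus_{a,b}\ \Omega(a,b)\otimes_R\Hom(G(a),G'(b)),\\
d\nu &=& \partial\nu+(d_{G'}+G'(\xi))\,\nu+\nu\,(d_G+G(\xi)).
\end{eqnarray*}
The element $m=d_G+G(\xi)$ satisfies $\partial m+m^2=\omega_G$, and likewise
for $G'$. So $d^2=0$, and composition of these elements is a chain map. For
diagrams with several boxes we use the tensor product of the algebras
$\Omega$. An element defined in a disc extends by the identity to any larger
diagram, and this too is a chain map.

Let $M=\bigoplus M_a\otimes a$ be a curved complex of curvature $\omega$ over
an $R$-algebra, with the $M_a$ free and $d_M=\sum m_\alpha\otimes\alpha$.
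Substituting $m_\alpha$ for $\xi_\alpha$ kills $\partial\xi$. It therefore
gives a chain map, compatible with composition,
$$
\mc N(G,G')\lra\Hom(G(M),G'(M)),\qquad\nu\mapsto\nu_M.
$$
If $M=[g]$ for a braid word $g$, then $G(M)$ is the curved complex of $G$ with
$g$ in the box. If $d_M$ is block triangular then so is $\nu_M$. Applying this
to a cone shows that, for a cycle $\nu$, the maps $\nu_M$ commute up to
homotopy with chain maps $M\to M'$.

\begin{prop} \label{slide}
Let $G$ consist of a box and one more strand passing over its $n$ bottom legs.
Let $G'$ be the diagram in which that strand passes over the $n$ top legs
instead. There is a cycle $\eta\in\mc N(G,G')$ of bidegree $(0,0)$ such that
$\eta_{[g]}$ is a homotopy equivalence for every braid word $g$. The same
holds for a strand passing under the legs.
\end{prop}

\begin{proof}
First set the labels to zero. Reidemeister II moves give homotopy equivalences
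$\eta_a\colon G(a)\to G'(a)$. They have bidegree $(0,0)$, because $G$ and $G'$
each have $n$ crossings, all of the same sign. Each of the functors $G,G'$
adds a disjoint arc $\ell$ and then braids some ends. Hence
\begin{equation} \label{conc}
H^*\Hom(G(a),G'(b))\ \cong\ \Hom(a\sqcup\ell,\,b\sqcup\ell)
\end{equation}
is concentrated in degree $h=0$.

We claim that $\eta_bG(\alpha)\simeq G'(\alpha)\eta_a$ for all
$\alpha\colon a\to b$. The morphisms between matchings are generated by dots
and by saddles between matchings, since two matchings which glue to $c$
circles are joined by $n-c$ such saddles \cite{Kh}. For a saddle, both sides
are nonzero elements of degree $-1$ in (\ref{conc}), and there is only one
such element. For dots, the operator $x_e$ on a leg of the box is homotopic,
in both $G$ and $G'$, to the operator at the outer end of that leg. The latter
commutes with $\eta_a$. This proves the claim.

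Now restore the labels. Let $\Omega^p$ be the part of $\Omega$ of $h$-degree
$p$, counting the labels as well as the arrows. Write $d=d_0+d_+$, where $d_0$
is the undeformed differential of the Hom complexes and $d_+$ raises $p$.
Start with $\eta^0=\sum\eta_a$. Suppose $\eta^0,\dots,\eta^p$ have been chosen
so that $d(\eta^0+\dots+\eta^p)$ involves only $\Omega^{>p}$. Its component in
$\Omega^{p+1}\otimes\Hom^{-p}$ is a $d_0$-cycle. It is a boundary
$d_0\eta^{p+1}$, by the claim if $p=0$ and by (\ref{conc}) if $p>0$. The Hom
complexes are bounded, so the process ends with a cycle $\eta$.

At labels zero, $\eta_{[g]}$ is triangular for the homological degree of
$[g]$, with the $\eta_a$ on the diagonal. So it is a homotopy equivalence
there, and hence for all labels as in Lemma~\ref{reid}.
\end{proof}

\subsection{Traces and the full twist}

Let $P$ be the positive half twist on $n$ strands and $\Phi=P^2$ the full
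twist, labelled by $y$. Changing the crossings of one factor $P$ gives a chain
map $\psi\colon[\Phi]\to[PP^{-1}]\simeq[1]$ of bidegree $(0,0)$. On the
summand $\Phi_o$ it is an isomorphism multiplied by
\begin{equation} \label{Eo}
E_o=\prod_{i<j,\ o(i)\ne o(j)}(y_i+y_j).
\end{equation}
Write $\Bx$ for the diagram consisting of the box alone, and
$\mc N=\mc N(\Bx,\Phi\Bx)$.

For $w\in S_n$ choose a braid word $g$ joining the $i$th bottom point to the
$w(i)$th top point for each $i$. Then $M=[g]$ has curvature $\omega$ over
$\Bbbk[y]$, where $y_i'$ acts as $y_{w(i)}$. Define
$$
c_w\colon\mc N\lra\Bbbk[y],\qquad
c_w(\nu)=\tr\big((\psi\cdot1_M)\circ\nu_M\big).
$$
This is a $\Bbbk[y]$-linear chain map of $\delta$-degree $2n$.

\begin{lemma} \label{gkm}
Let $\nu$ be a cycle of $\mc N$ or of $\mc N/H\mc N$. Then $c_w(\nu)$ does not
depend on the choice of $g$. For each transposition $\tau=(i\,j)$,
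$$
c_w(\nu)\equiv c_{\tau w}(\nu)\pmod{y_i+y_j}.
$$
\end{lemma}

\begin{proof}
Two words with the same permutation differ by Reidemeister moves and crossing
changes. Their curved complexes are therefore homotopy equivalent once all
$y_a+y_b$ with $a\ne b$ are inverted. The first statement follows from the
naturality of $\nu$ and the symmetry of the trace.

For the second, take $g=g_1\sigma_lg_2$, where the strands crossing at
$\sigma_l$ have labels $y_i$ and $y_j$, and set $y_i=y_j$. Then $[g]$ is the
cone of a map from $[g_1g_2]$ to $N=[g_1]U_l[g_2]$, where $U_l$ is the
unoriented resolution of $\sigma_l$. By triangularity,
$$
c_w(\nu)=c_{\tau w}(\nu)+\tr\big((\psi\cdot1_N)\circ\nu_N\big).
$$
The ground ring is still a domain. So it suffices to show that $\psi\cdot1_N$
is null-homotopic after inverting the $y_a+y_b$ with $\{a,b\}\ne\{i,j\}$.

The half twist has positive words beginning with $\sigma_l$ and positive words
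ending with $\sigma_l$. As $\Phi$ is central, $\Phi=\gamma\sigma_l^2$ for a
positive pure braid $\gamma$. Strands $l$ and $l+1$ of $\gamma$ have linking
number zero, so they do not cross. Thus in $\Phi g_1=g_1\gamma\sigma_l^2$ we
can undo $\gamma$ by invertible crossing changes.

The crossing $\sigma_l$ has $\zeta=0$. So $[\sigma_l]U_l$ is the complex
$U_l\to U_l\langle1\rangle\oplus U_l\langle-1\rangle$, whose second component
is the identity, and it is equivalent to $U_l\langle1\rangle$ up to a shift of
$h$. We conclude that $[\Phi]N\simeq N\langle2\rangle$ up to a shift of $h$.
Braids are invertible, so $\End(N)\simeq\End(U_l)$, which lies in degrees
$\delta\le0$. The cohomology of $\Hom([\Phi]N,N)$ therefore lies in degrees
$\delta\le-2$. But $\psi\cdot1_N$ has degree $0$.
\end{proof}

Put $c=\sum_{w\in S_n}c_w$ and $\Delta=\prod_{i<j}(y_i+y_j)$. Pairing $w$ with
$\tau w$ shows that $c(\nu)$ is divisible by $\Delta$ for every cycle $\nu$.
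We want to divide by $\Delta$ and then set $y=0$. This requires division at
the level of chains, which the positivity of $\Phi$ makes possible.

\begin{lemma} \label{bound}
The complex $\mc N$ is homotopy equivalent over $R$ to a complex $\mc N'$ of
free $R$-modules whose generators all have $\delta\ge-2n$.
\end{lemma}

\begin{proof}
The complex $\mc N$ is free over $R$, bounded below in $h$, and finitely
generated over $\Bbbk$ in each degree $h$. So it is the sum of a contractible
complex and a minimal one. The generators of the latter have the degrees of
the cohomology of $\mc N/(H,y,y')$.

This quotient is the Hochschild cochain complex of the arc ring
$\bigoplus\Hom(a,b)$ at $H=0$, relative to its idempotents, with coefficients
in $\bigoplus\Hom(a,[\Phi]b)$. Its cohomology is computed by normalised
cochains, i.e.\ by the paths which avoid the arrows $\xi_{1_a}$. These paths
have $\delta\ge0$. Filtering by path length, it remains to show that at
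$H=y=0$ the cohomology of $\Hom(a,[g]b)$ has $\delta\ge-2n$ for every positive
braid word $g$ and all matchings $a,b$.

For the empty word this holds because $a$ and $b$ form at most $n$ circles.
The complex $[\sigma_l]b$ has terms $b$ and $U_lb$. Either $U_lb$ is a
matching, or it contains a circle and $[\sigma_l]b\simeq b\langle1\rangle$ up
to a shift of $h$. The bound follows by induction on the length of $g$.
\end{proof}

\begin{prop} \label{theta}
There is a $\Bbbk[y]$-linear chain map $\theta\colon\mc N\to\Bbbk[y]$ of
$\delta$-degree $2n$ such that $\Delta\theta$ is homotopic to $c$.
\end{prop}

\begin{proof}
Restrict $c$ to $\mc N'$. As a $\Bbbk[y]$-module $\mc N'$ has a basis of
elements $\nu$ with $\delta(\nu)\ge-2n$, namely the generators multiplied by
monomials in $y'$. If $\delta(\nu)>-2n$ then $c(\nu)=0$, since $\Bbbk[y]$ has
nothing in positive $\delta$-degree.

If $\delta(\nu)=-2n$ then $c(\nu)$ lies in $\F_2[y]$, so it can be computed
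modulo $H$. Moreover $d\nu$ has degree $-2n-1$ and so is divisible by $H$.
Thus $\nu$ is a cycle modulo $H$, and $\Delta$ divides $c(\nu)$ by
Lemma~\ref{gkm}.

Hence $c/\Delta$ is a chain map $\mc N'\to\Bbbk[y]$. Let $\theta$ be its
composite with the equivalence $\mc N\to\mc N'$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Cables and Stein domains} \label{sec-stein}

\subsection{Lowering the framing}

Fix an oriented link with components $\Lambda_1,\dots,\Lambda_m$ and framings
$f_i$. Let $L^f$ be the cable with $n_i$ parallel copies of $\Lambda_i$, and
$L^{f-1}$ the cable for the framings $f_i-1$. Put $n=\sum n_i$. An orientation
of either cable has a \emph{weight} $\beta\in\Z^m$, where $\beta_i$ counts the
copies of $\Lambda_i$ with signs. The self-linking number of a closed braid is
its writhe minus its number of strands.

\begin{theorem} \label{cable}
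Suppose that $L^f$, with an orientation $o'$ of weight $\beta$, is a closed
braid of self-linking number $\slk$. Then in $\BN(L^{f-1})$,
$$
q\Big(\sum_{o\text{ of weight }\beta}\s_o\Big)\ \ge\ \slk+\,n-\sum_i\beta_i^2.
$$
\end{theorem}

\begin{proof}
Write the framed link as the closure of a string link with the blackboard
framing. Let $T$ be the cable of this string link, with all strands oriented
upwards. In this proof $\Bx$ is a row of $m$ boxes, one for each cable, and
$\Phi$ is the row of $m$ full twists. Thus $L^f$ and $L^{f-1}$ are the
closures of $T$ and $\Phi^{-1}T$.

The complex $\mc N(\Bx,\Phi\Bx)$ is the tensor product over $\Bbbk$ of those
of the separate boxes. We take the tensor products of the maps $\theta$ and
$c$. Proposition~\ref{theta} remains true, with $w$ running over
$\prod S_{n_i}$. The factors of $\Delta$ and $E_o$ now come from pairs of
strands in the same cable.

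In the closed braid diagram the deformed cycle representing $\s_{o'}$
satisfies $\delta+\wri(o')=\slk$. Transport it to the closure of $T$ by
Lemma~\ref{reid}, using the labels $y'$. We obtain a homogeneous cycle
$u\in\Hom([1],[T])$ with
\begin{equation} \label{degu}
\delta(u)+n+\wri(T,o')=\slk.
\end{equation}
Each equivalence commutes with the operators $x_e$ outside its disc, so it
preserves colourings. After inverting $H$, therefore, $u$ is an isomorphism
$1_{o'}\to T_{o'}$ and is zero on the other colourings.

Move the boxes one at a time down their cables, from the top of $T$ to the
bottom. Each step is a planar isotopy or a move as in
Proposition~\ref{slide}. Composing gives a cycle $\eta\in\mc N(\Bx T,T\Bx)$
which is a homotopy equivalence on braids. Here $T$ is labelled by $y'$ in the
source and by $y$ in the target.

For each cable and each colour, list the variables $y'$ of the strands with
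that colour under $o'$, and raise them to the powers $0,1,2,\dots$ in turn.
Let $\mu(y')$ be the product of all these powers. Define
$$
\lambda\colon\Hom([T],[\Phi])\lra\Bbbk[y],\qquad
\lambda(v)=\theta\big((v\cdot1_\Bx)\circ\eta\circ(1_\Bx\cdot\mu u)\big).
$$
This is a $\Bbbk[y]$-linear chain map of $\delta$-degree $2n+\delta(u)$.

We compute $\lambda$ on cohomology with $H$ inverted. By Lemma~\ref{colour}
this cohomology has a basis of homogeneous cycles $v_o$, which induce
isomorphisms $T_o\to\Phi_o$ and vanish on other colourings. Let $\nu$ be the
argument of $\theta$ for $v=v_o$, and evaluate it on a braid $M$ with
permutation $w$. The map $\nu_M$ is null-homotopic unless the braid carries
the bottom colouring $o'$ to the top colouring $o$, that is, unless
$o\circ w=o'$. In that case it is $w(\mu)$ times an isomorphism on $M_o$, and
zero on the other summands. Here $w(\mu)$ is obtained from $\mu$ by putting
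$y_i'=y_{w(i)}$. The units of $\F_2[H^{\pm1},y]$ are the powers of $H$, so by
(\ref{Eo})
$$
c_w(\nu)=\begin{cases}H^jE_o\,w(\mu)&\text{if }o\circ w=o',\\
0&\text{otherwise.}\end{cases}
$$
The exponent $j$ is fixed by the $\delta$-degree and does not depend on $w$.

A permutation with $o\circ w=o'$ exists exactly when $o$ has weight $\beta$.
The sum of $w(\mu)$ over these permutations is then the product of the
Vandermonde determinants of the sets of strands of one colour in one cable,
which is $\Delta/E_o$. Hence $\lambda(v_o)$ is a power of $H$ if $o$ has
weight $\beta$, and zero otherwise.

Now set $y=0$. The trace pairing is perfect, so $\lambda(v)=\tr(z\circ v)$ for
a cycle $z\in\Hom([\Phi],[T])$ with $\delta(z)=\delta(u)$. This Hom complex is
the complex of $L^{f-1}$ shifted by $\langle-n\rangle$. The pairing is
diagonal in the colourings, so at $H=1$ the class of $z$ is the sum in the
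theorem. Its filtration degree is at least
$$
\delta(u)+n+\wri(T,o')-\wri(\Phi,o').
$$
Since $\wri(\Phi,o')=\sum(\beta_i^2-n_i)$, the result follows from
(\ref{degu}).
\end{proof}

\subsection{Stein handles}

We use the following facts \cite{Go, CE}. A Stein domain is built from $B^4$
and 1-handles by attaching 2-handles along a Legendrian link with framings
$\tb-1$. Attaching further 2-handles in this way gives a Stein domain, and
such a handle cancels a 1-handle over which it runs geometrically once. If
there are no 1-handles, $c_1$ evaluates on the 2-handles as the rotation
numbers of their attaching circles. We also use that a Legendrian link in
$S^3$ has a transverse push-off, which can be written as a closed braid of
self-linking number $\tb-\rot$ \cite{Be}.

\medskip

\noindent\emph{Proof of Theorem \ref{stein}}.
Attaching 2-handles is injective on $H_2$, so it does not change
$z_\beta(\Sigma)$. After cancelling the 1-handles we may thus assume that $W$
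is $B^4$ with 2-handles attached along a Legendrian link
$\Lambda_1\cup\dots\cup\Lambda_m$. We may also assume that some orientation of
$\Sigma$ has class $\beta$, so that $\beta\in\Z^m$.

Isotope $B$ to a concentric ball in $B^4$, and arrange that $\Sigma$ meets the
$i$th handle in $n_i$ parallel cores. Put $f_i=\tb(\Lambda_i)$. Then
$\Sigma\cap B^4$ is a cobordism of Euler characteristic $\chi(\Sigma)-n$ from
$L^{f-1}$ to $L$. By (b) it sends the sum in Theorem~\ref{cable} to
$z_\beta(\Sigma)$.

The cable $L^f$ is Legendrian, being formed by push-offs in the Reeb
direction. With an orientation of weight $\beta$ it has
$\tb=\beta^2+\sum\beta_i^2$ and $\rot=\pm\,c_1\cdot\beta$. By (d) we may
replace $\beta$ by $-\beta$, so we may take
$\slk=\beta^2+\sum\beta_i^2+|c_1\cdot\beta|$. Theorem~\ref{cable} now gives
$q(z_\beta(\Sigma))\ge(\beta^2+|c_1\cdot\beta|+n)+(\chi(\Sigma)-n)$.
\hfill$\square$\medskip

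We will need to close up complex curves with boundary.

\begin{lemma} \label{cap}
Let $W$ be a compact complex surface with strictly pseudoconvex boundary and
no $(-1)$-curves. Let $D\subset W$ be a smooth complex curve transverse to
$\partial W$. One can attach 2-handles along $\partial D$ so that the result
$W'$ admits a Stein structure with $c_1(W')|_W=c_1(W)$, and the union $D'$ of
$D$ with the cores satisfies
$$
\chi(D')+D'^2+|c_1(W')\cdot D'|\ \ge\ 0.
$$
\end{lemma}

\begin{proof}
By a theorem of Bogomolov and de Oliveira \cite{BO}, the complex structure of
such a $W$ can be deformed to a Stein structure, keeping the boundary strictly
pseudoconvex. This changes neither $c_1$ nor the isotopy class of the contact
structure on $\partial W$.

The link $\partial D$ is positively transverse. Its self-linking number
relative to $D$ is the normal Euler number of $D$ minus $c_1(W)\cdot D$, both
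taken relative to one trivialisation of the contact planes along $\partial D$.
Since $TW|_D$ is the sum of the tangent and normal bundles of $D$, this number
is $-\chi(D)$. A Legendrian approximation to $\partial D$ therefore has
$\tb-\rot=-\chi(D)$ relative to $D$. Attach Stein handles along its $l$
components. Then $\chi(D')=\chi(D)+l$, $D'^2=\tb-\,l$ and
$c_1(W')\cdot D'=\pm\rot$, which gives the inequality.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Closed surfaces} \label{sec-closed}

\subsection{The abelian cover}

Let $X$ and $C$ be as in Theorem~\ref{main}. The quotient of $H_1(X;\Z)$ by
its odd torsion is a group $\Gamma=\Z^d\times\Gamma_0$, where $\Gamma_0$ is a
finite 2-group and $d=b_1(X)>0$. Let $\pi\colon\wt X\to X$ be the
corresponding cover. Tildes will denote preimages under $\pi$. The Albanese
map lifts to a proper holomorphic map $\wt X\to\C^{d/2}\cong\R^d$, under which
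$\Z^d$ acts by integer translations.

\begin{lemma} \label{exhaust}
Every compact subset of $\wt X$ lies in the interior of a connected compact
domain $W$ with no $(-1)$-curves, whose boundary is strictly pseudoconvex and
transverse to $\wt C$.
\end{lemma}

\begin{proof}
In the Stein factorisation $\wt X\to Y\to\C^{d/2}$, the space $Y$ is a normal
surface finite over $\C^{d/2}$, and so is Stein. The first map is an
isomorphism away from a discrete subset of $Y$. Take a large generic sublevel
set of a smooth strictly plurisubharmonic exhaustion of $Y$, and let $W$ be
the appropriate component of its preimage. Since $X$ is minimal and carries a
nonzero holomorphic 2-form, $K_X$ is nef. So $\wt X$ has no $(-1)$-curves.
\end{proof}

Fix $\Sigma$ with boundary $L$. We may suppose that
$z=z_{[C]}(\Sigma)$ is nonzero, and we put $j=q(z)$. Choose a linear form
$v\colon\BN(L)\to\F_2$ with $v(z)=1$, which vanishes on classes with $q>j$ and
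in homological degrees other than that of $z$. Call an orientation $o$ of $L$
\emph{admissible} if $v(\s_o)=1$. All admissible orientations have the same
writhe. The equation $v(z)=1$ says that an odd number of orientations of
$\Sigma$ have class $[C]$ and admissible boundary.

Call a component of $\Sigma$ \emph{small} if the components of its preimage
are compact, and \emph{large} otherwise. We use the same words for components
of $\wt\Sigma$. There is an orientation of the large components of $\Sigma$
which has an odd number of extensions of class $[C]$ with admissible boundary.
Fix one such extension $o_0$.

Give each small component of $\wt\Sigma$ and each ball of $\wt B$ a
\emph{position} in $\Z^d$, equivariantly for $\Z^d$. Choose $r$ so that,
whenever a small component meets a ball, their positions differ by at most $r$
in each coordinate. Let $M$ be a large power of $2$, and put
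$$
Q_l=[1-l,\,M+l]^d\quad(l\in\Z),\qquad N=|\Gamma_0|\,M^d.
$$
The constants in all estimates $O(M^{d-1})$ below are independent of $M$.

A set $A$ of small components of $\wt\Sigma$ determines an orientation of
$\wt\Sigma$: pull back $o_0$, and reverse the components in $A$. For finite
$A$ let $[A]\in H_2(\wt X)$ be the sum of the classes of its members, oriented
by $o_0$.

\begin{lemma} \label{odd}
There is a set $A_0$ of small components, with positions in
$Q_0\setminus Q_{-2r}$, for which the following collection $\mc A$ has odd
cardinality. Its members are the sets $A$, obtained by adding to $A_0$ small
components with positions in $Q_{-2r}$, such that
\begin{itemize}
\item the orientation given by $A$ is admissible on every ball with position
in $Q_{-r}$, and
\item $\pi_*[A]=0$ in $H_2(X)$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider the $M\Z^d$-invariant sets of small components which are admissible
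on every ball, and whose part $A$ with positions in $Q_0$ has $\pi_*[A]=0$.
The 2-group $\Gamma/M\Z^d$ acts on this finite collection. A
$\Gamma$-invariant set is the preimage of a set of small components of
$\Sigma$, and $\pi_*[A]$ is then $N$ times their class. Since $N$ is a unit in
$\Z[\frac12]$, the fixed points are exactly the extensions counted when we
chose $o_0$. Their number is odd, so the whole collection has odd cardinality.

Divide the collection according to the part $A_0$ of $A$ with positions
outside $Q_{-2r}$, and choose $A_0$ so that its class is odd. The conditions
at the balls in $Q_0\setminus Q_{-r}$ involve only $A_0$ and its translates.
They hold because the class is nonempty. So this class is in bijection with
$\mc A$.
\end{proof}

\subsection{Joining the surface to the curve}

Cap off $(\Sigma,o_0)$ by an oriented surface in $B$, to get a closed surface
$S\subset X$. The integral classes of $S$ and $C$ differ by torsion of order a
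power of $2$. This difference is dual to $c_1$ of the flat line bundle of a
character of $\Gamma_0$, so it vanishes on the finite cover $\wt X/\Z^d$.
There is therefore a $\Z^d$-equivariant smooth complex line bundle on $\wt X$
with invariant sections $s_0$ and $s_1$ which vanish transversely, with
oriented zero sets $\wt S$ and $\wt C$.

Choose a smooth compactly supported $\varphi\ge0$ on $\wt X$ whose
$\Z^d$-translates sum to $1$. Let $\rho$ be the sum of its translates by the
lattice points of $Q_{r'}$. Here $r'$ is a constant, so large that $\rho=1$
near all balls and small components with positions in $Q_r$. For a third
invariant section $s_2$, let $Z$ be the zero set of
$$
\rho\,s_0+(1-\rho)\,s_1+\rho(1-\rho)\,s_2.
$$
Where $\rho$ is $0$ or $1$ we have $d\rho=0$, so this section is transverse to
zero there. As $M$ varies, the translates of the functions $\rho$ restrict to
only finitely many functions near a fixed compact fundamental domain. So one
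generic $s_2$ makes the section transverse to zero everywhere, for all $M$.

Thus $Z$ is a smooth oriented surface, and over each unit cube of $\R^d$ it is
a translate of one of finitely many models. Call the preimage of a
sufficiently wide neighbourhood of $\partial Q_0$, of width independent of
$M$, the \emph{border}. It lies over $O(M^{d-1})$ unit cubes. The surface $Z$
equals $\wt S$ on the inner side of the border and $\wt C$ on the outer side.

\medskip

\noindent\emph{Proof of Theorem \ref{main}}.
By Lemma~\ref{exhaust} choose $W$ containing the support of $\rho$ in its
interior. Discard from both $\wt C\cap W$ and $Z\cap W$ the components which
miss this support; these are the same for the two surfaces. Let $D$ be what
remains of $\wt C\cap W$. Form $D'\subset W'$ as in Lemma~\ref{cap}, and let
$Z'$ be what remains of $Z\cap W$, capped off by the same cores.

The sections defining $Z$ and $\wt C$ agree outside the support of $\rho$, so
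$[Z']=[D']$. Apply the Gauss-Bonnet formula in a metric which is pulled back
from $X$ near that support. The finiteness of the local models gives
$$
\chi(Z')-\chi(D')=N\big(\chi(S)-\chi(C)\big)+O(M^{d-1}).
$$

Remove from $Z'$ the interiors of the balls with positions in $Q_r$. Among the
components of the result are the small components of $\wt\Sigma$ with
positions in $Q_0$. Call those with positions in $Q_{-2r}$ \emph{free}. A
component which misses the border lies on its inner side, so it is a compact
component of $\wt\Sigma$. If the border is wide enough, it is therefore free.
Hence only $O(M^{d-1})$ components are not free. Puncture each of them by
removing one more small ball, and call the resulting surface $\Sigma'$. Then
\begin{equation} \label{chi}
\chi(\Sigma')-\chi(D')=N\big(\chi(\Sigma)-\chi(C)\big)+O(M^{d-1}).
\end{equation}

Orient $\Sigma'$ as part of $Z'$, and then reverse the components in a set $A$
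consisting of $A_0$ and some free components. The class of this orientation is
$$
\beta_A=[D']-2[A]\ \in\ H_2(W').
$$
The map $H_2(W)\to H_2(W')$ is injective, so $\beta_A$ determines $\pi_*[A]$.
By Lemma~\ref{odd} there is therefore a class $\beta$, of the form $\beta_A$
with $A\in\mc A$, having the following property: an odd number of sets $A$
have $\beta_A=\beta$ and are admissible on all balls in $Q_{-r}$.

Since $c_1(W)$ is pulled back from $X$ and $\pi_*[A]=0$, we have
$c_1(W')\cdot\beta=c_1(W')\cdot D'$. Admissible orientations have the same
writhe as $\partial o_0$, and there are $O(M^{d-1})$ balls outside $Q_{-r}$.
So (\ref{square}) gives $\beta^2=D'^2+O(M^{d-1})$. By Theorem~\ref{stein},
Lemma~\ref{cap} and (\ref{chi}),
\begin{equation} \label{lower}
q\big(z_\beta(\Sigma')\big)\ \ge\ N\big(\chi(\Sigma)-\chi(C)\big)+O(M^{d-1}).
\end{equation}

For an upper bound we evaluate a linear form on $z_\beta(\Sigma')$. On each
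ball in $Q_{-r}$ take $v$. Every other ball meets only components which are
not free, and $A_0$ determines an orientation of these. On such a ball take
the coefficient of the corresponding canonical generator. The tensor product
of these forms counts the sets $A$ just described, so its value on
$z_\beta(\Sigma')$ is $1$.

There are $N+O(M^{d-1})$ factors $v$, each vanishing in filtration degrees
above $j$. The remaining $O(M^{d-1})$ factors are forms on $\BN$ of $L$ or of
the unknot, where filtration degrees are bounded. By (c),
$$
q\big(z_\beta(\Sigma')\big)\ \le\ Nj+O(M^{d-1}).
$$
Compare this with (\ref{lower}), divide by $N$ and let $M\to\infty$. We obtain
$j\ge\chi(\Sigma)-\chi(C)$.
\hfill$\square$\medskip

\subsection{Connected sums}

\noindent\emph{Proof of Theorem \ref{sums}}.
Put $B$ in the first summand, and make $\Sigma$ transverse to the $k-1$
separating spheres. Cutting along them gives surfaces $\Sigma_i$ in the
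complements of some balls in $X_i$, with $\sum\chi(\Sigma_i)=\chi(\Sigma)$.

If $C_i$ is empty let $z_i=z_0(\Sigma_i)$. Otherwise $[C_i]\ne-[C_i]$, since
$X_i$ is K\"ahler, and we let
$$
z_i=z_{[C_i]}(\Sigma_i)+z_{-[C_i]}(\Sigma_i)=(1+\iota)\,z_{[C_i]}(\Sigma_i).
$$
In both cases Theorem~\ref{main} and (d) give
$q(z_i)\ge\chi(\Sigma_i)+2g(C_i)$.

Each separating sphere contributes a link $J$ on one side and its mirror image
on the other. The cobordism $J\times[0,1]$ from their split union to the empty
link has Euler characteristic zero. By (b) it sends a pair of canonical
generators to $1$ if the orientations match, and to $0$ otherwise. Apply these
maps to $z_1\otimes\dots\otimes z_k$. The result is the sum of
$\s_{\partial o}$ over the orientations $o$ of $\Sigma$ whose class in each
summand is $\pm[C_i]$.

The surface $\Sigma$ is connected, and both of its orientations qualify. So
the result is the sum of the two canonical generators of $K$. By (a),
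$$
s(K)+1\ \ge\ \chi(\Sigma)+2\sum g(C_i)\ =\ 1-2g(\Sigma)+2\sum g(C_i).
$$
For a closed surface, remove a small ball centred on it, so that $K$ is the
unknot.
\hfill$\square$\medskip

\subsection{When Theorem~\ref{main} fails} \label{sec-fails}

Suppose that a four-manifold contains a sphere of square $m>0$. Two parallel
copies of it give a pair of discs $\Sigma$ bounded by the torus link
$T(2,2m)$. With opposite orientations on its components this is a negative
link, whose Khovanov homology in degree $h=0$ lies in quantum degrees $-2$ and
$0$. So $q(z_0(\Sigma))\le0$ while $\chi(\Sigma)=2$, and the inequality of
Theorem~\ref{main} fails for $C=\emptyset$.

In particular it fails for $\mathbb{CP}^2$. It also fails for a surface $X$ as
in Theorem~\ref{main} \emph{with its orientation reversed}, whenever $X$
contains a $(-2)$-curve. The resolution of a nodal ample surface in an abelian
threefold is an example. So on these closed manifolds Khovanov homology shows
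the asymmetry between the holomorphic and antiholomorphic orientations that
was anticipated in \cite{KT}.

\medskip

\begin{rmk}
It is natural to ask whether Theorem~\ref{main} holds for every K\"ahler
surface with nef canonical class, and we have not proved this. Our argument
needs a cover which is exhausted by pseudoconvex domains and contains large
regions with comparatively small boundary. It says nothing about simply
connected surfaces, or about those whose Albanese image is a curve.
\end{rmk}

\end{document}
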